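# Dimension subgroups and normal complements in integral group rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, for every prime $p$, a finite $p$-group that has no normal complement in the group of normalized units of its integral group ring. This answers Dennis's question in the negative for nilpotent groups. The obstruction is an element of a dimension quotient, produced by the method of Bartholdi and Mikhailov. For it to obstruct a complement, it has to be far from central. We therefore also show that dimension quotients need not be central, answering a question of Gupta and Kuz'min.

## 1. Introduction

A finite group $G$ is a subgroup of the group $V(\mathbb ZG)$ of units of augmentation $1$ in its integral group ring. If $G$ is abelian, it is a direct factor, by a theorem of Higman. The *normal complement problem*, raised by Dennis [8], asks whether $G$ always has a normal complement in $V(\mathbb ZG)$, or equivalently whether it is a retract of $V(\mathbb ZG)$. The answer is negative for some Frobenius groups, but the case of nilpotent groups has remained open. Our main result settles it.

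**Theorem A.** *For every prime $p$ there is a finite $p$-group $G$ with no normal complement in $V(\mathbb ZG)$. In fact, $G$ is not a retract of the unit group of any ring.*

We obtain this by comparing the lower central series of $G$ and of $V(\mathbb ZG)$. Let $\varpi(G)$ be the augmentation ideal of $\mathbb ZG$, and let $\delta_n(G)=G\cap(1+\varpi(G)^n)$ be the $n$th dimension subgroup. Then
$$\gamma_n(G)\le G\cap\gamma_n(V(\mathbb ZG))\le\delta_n(G),$$
and the first inclusion is an equality if $G$ has a normal complement. So we may look for obstructions in $\delta_n(G)/\gamma_n(G)$.

Gupta and Kuz'min proved that this quotient is abelian [9], and asked whether it is central in $G/\gamma_n(G)$ [16, Problem 12.22(a)]. The proof of Theorem A requires a negative answer.

**Theorem B.** *For every prime $p$ and every $k$ there are an integer $n$ and a finite $p$-group $G$ such that $\gamma_n(G)=1$ and $\delta_n(G)$ is not contained in the $k$th term of the upper central series of $G$.*

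### 1.1. History of the normal complement problem

A torsion-free normal complement implies that $\mathbb ZG$ determines $G$, and this motivated much of the early work; see [23, Chapter 4]. Complements exist for circle groups of finite nilpotent rings [22, 17]. They also exist for groups with an abelian normal subgroup whose quotient is abelian of odd order [6].

Roggenkamp and Scott found metabelian, non-nilpotent groups without a normal complement [19]. They later solved the isomorphism problem for finite nilpotent groups by a method that does not produce complements [20]. Over $\mathbb F_2$, there are $2$-groups without a normal complement in the unit group [14]. This does not decide the integral question, since units need not lift to $\mathbb Z$.

The first non-trivial dimension quotient is due to Rips [18]. Hurley and Sehgal showed that the smaller Lie dimension subgroups can also exceed $\gamma_n(G)$ [12]. Bartholdi and Mikhailov obtained $p$-torsion in dimension quotients for all $p$ from the homotopy groups of spheres [1].

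### 1.2. Lie rings

The construction of [1] starts from a Lie element that is a sum of certain associative products, but is not a sum of the corresponding brackets. It then places high powers of the factors deep in the lower central series. Exponents and depths are balanced so that only the intended products reach depth $n$, and roots are adjoined to pass from Lie rings to groups.

We use this mechanism, though none of the theorems of [1]. Our Lie element comes from Jacobson's formula for $(x+y)^p$, as in Cohn's counterexample to the Birkhoff–Witt theorem [7].

Theorem B has no analogue for Lie rings, where the adjoint representation gives $[\delta_n(L),L]=\gamma_{n+1}(L)$; see [2, 13] for the dimension series in that setting. The reason is that our element depends on $x,y$ like a $p$th power. A derivation annihilates it, but a unipotent automorphism moves it.

### 1.3. Main statement and sketch of proof

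We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Commutators are left-normed, and $[g,{}_kh]=[g,h,\dots,h]$ has $k$ copies of $h$.

**Theorem 1.1.** *Given a prime $p$ and $k\ge2$, there are an integer $n$, a finite $p$-group $G$ with $\gamma_n(G)=1$, and $w,t\in G$ such that*
$$w\in\delta_n(G),\qquad [w,t,t]\in\gamma_n(V(\mathbb ZG)),\qquad [w,{}_kt]\ne1 .$$

In §3 we construct $w$ and $t$ in a filtered group, with $w-1$ a sum of products $(y_1-1)\cdots(y_\ell-1)$ of large total depth. By §2 we may enlarge the group so that the $y_i$ are iterated commutators with independent elements $\sigma_i$. Each product is then the leading term of an iterated commutator of units.

Modulo a power of $p$, this expresses $w$ as a product of long commutators, up to an error term. The error is central modulo such commutators (§§4–5), so one commutation with $t$ removes it. Lifting the units to $\mathbb ZG$ creates a second central error, which a second commutation with $t$ removes (§6).

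## 2. Filtered groups

A *filtration* of a group $G$ is a series $G=G_1\ge G_2\ge\cdots$ with $[G_a,G_b]\le G_{a+b}$. A subgroup $Y$ is filtered by $Y_a=Y\cap G_a$. We often use the facts that finitely generated nilpotent groups are residually finite and that their subgroups are finitely generated. In such a group, a non-trivial element of $p$-power order survives in a finite $p$-quotient.

For $r\ge0$ and $\ell\ge1$, let $\mathfrak p_{r,\ell}(G)$ be the additive span of the products
$$(g_1-1)\cdots(g_m-1)\quad\text{with } m\ge\ell,\quad g_i\in G_{8+r_i},\quad r_i\ge0,\quad \textstyle\sum r_i\ge r.$$
The shift by $8$ is explained by (2.2) below. These are ideals of $\mathbb ZG_8$, and
$$\mathfrak p_{r,\ell}\subseteq\varpi(G_8)^\ell,\qquad \mathfrak p_{r,\ell}\,\mathfrak p_{r',\ell'}\subseteq\mathfrak p_{r+r',\ell+\ell'}.$$
From $g^\sigma-g=([g,\sigma]-1)+(g-1)([g,\sigma]-1)$ we get
$$x^\sigma-x\in\mathfrak p_{r+1,\ell}\qquad\text{for all }x\in\mathfrak p_{r,\ell},\ \sigma\in G.\tag{2.1}$$

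Let $a\ge1$, $1\le s\le4$, $r\ge0$ and $y\in G_{a+rs}$. A *chain of type $(a,s,r)$ ending at $y$* consists of $\sigma\in G_s$ and $u_j\in G_{a+js}$, for $0\le j\le r$, such that
$$[u_j,\sigma]=u_{j+1}\ \ (j<r),\qquad u_r=y,\qquad [y,\sigma]=1.$$
Chains are *independent* if the element $\sigma$ of each commutes with all the elements of the others. We call $G$ *saturated* if every finite list of data $(y,a,s,r)$, with repetitions allowed, is realized by independent chains.

In a saturated group, chains of type $(1,1,r)$, and of type $(s,s,1)$ for $s=1,2,4$, show that
$$G_b=\gamma_b(G)\ \text{ for all }b,\qquad G_8\le G'''.\tag{2.2}$$

**Lemma 2.1.** *Let $G$ be filtered with $G_n=1$, where $n\ge5$. Then $G$ embeds in a saturated group $\Omega$ with $\Omega_n=1$ and $G_b\le\Omega_b$ for all $b$.*

*Proof.* List all data $(y_i,a_i,s_i,r_i)$ in $G$, each infinitely often. Let $F$ be the free product of $G$ with the free group on symbols $u_{ij}$, $0\le j<r_i$, and put $u_{ir_i}=y_i$. Give $F$ the smallest filtration for which $G_b\le F_b$ and $u_{ij}\in F_{a_i+js_i}$. The retraction $F\to G$ that kills the new symbols maps $F_b$ into $G_b$. Hence $G$ embeds in $F/F_n$.

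Let $\sigma_i$ be the automorphism of $F$ that sends $u_{ij}$ to $u_{ij}u_{i,j+1}$ for $j<r_i$, and fixes $G$ and the other symbols. These automorphisms commute with each other. For each $i$, the subgroups
$$\{f\in F_b: f^{\sigma_i}\in fF_{b+s_i}\}$$
form a filtration containing the prescribed elements, so they equal $F_b$. Thus $\sigma_i$ acts trivially on $F_b/F_{b+s_i}$, and it induces an automorphism of $F/F_n$.

Let $G^+$ be the semidirect product of $F/F_n$ with the free abelian group on the $\sigma_i$. Let $G^+_b$ be generated by the image of $F_b$ and the $\sigma_i$ with $s_i\ge b$. This is a filtration with $G^+_n=1$, and every finite list of data in $G$ is realized in $G^+$. Take for $\Omega$ the union of $G\le G^+\le G^{++}\le\cdots$. ∎

## 3. A non-central dimension element

**Proposition 3.1.** *Given a prime $p$ and $k\ge1$, there are $n\ge9$, a filtered group $G$ with $G_n=1$, and $w,t\in G$ such that $w-1\in\mathfrak p_{n,1}(G)$ and $[w,{}_kt]$ has order $p$.*

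The proof occupies this section. By Jacobson's formula [15, §V.7], there is an integral Lie polynomial $\alpha(x,y)$, homogeneous of degree $p$, with
$$\alpha\equiv(x+y)^p-x^p-y^p\pmod p$$
in $\mathbb Z\langle x,y\rangle$. Hence
$$\alpha=\sum_{j=1}^m v_{j1}\cdots v_{jp},\qquad v_{ji}\in\mathbb Zx+\mathbb Zy,\tag{3.1}$$
where in each summand either all factors agree up to sign, or one factor is divisible by $p$.

Let $\chi$ denote the coefficient of $x^{p-1}y$. Then $\chi(\alpha)\equiv1\pmod p$. On the other hand, for each $j$, the value of $\chi$ on any bracket of $v_{j1},\dots,v_{jp}$, in any order, is divisible by $p$.

Call $\{(j,1),\dots,(j,p)\}$ a *row*. Fix an integer $K>p(k+17)$. Choose positive multiples $c_{ji}$ and $c$ of $K$ with the following properties, in which repetitions of indices are allowed:

1. A sum of $p-1$ of the $c_{ji}$ is less than $c$.
2. A sum of $p$ of the $c_{ji}$ equals $c$ if and only if the indices form a row.

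To see that this is possible, consider the rational vector space of arrays with equal row sums. Each unwanted equality in (2) defines a proper subspace. Choose a point outside these subspaces and near the all-ones array, and rescale it.

Put $n=c-8p$. Let $L$ be the free nilpotent Lie algebra of class $p$ over $\mathbb Q$ on $x_0,y_0,\dots,x_k,y_k$. For $v=ax+by$ write $v^{(s)}=ax_s+by_s$, with $v^{(k+1)}=0$. Let $t$ be the automorphism of $L$ given by $v^{(s)}\mapsto v^{(s)}+v^{(s+1)}$. We use two kinds of weighted generators, with $0\le s\le k$:

- the *light* generators $v^{(s)}$, for all $v\in\mathbb Qx+\mathbb Qy$, of weight $9+s$;
- the *heavy* generators $p^{c_{ji}}v_{ji}^{(s)}$, of weight $c_{ji}+s$.

Let $L_a$ be the $\mathbb Z$-span of the generators and their iterated brackets of total weight at least $a$. Then
$$L_9=L,\qquad [L_a,L_b]\subseteq L_{a+b},\qquad (t-1)L_a\subseteq L_{a+1}.$$
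Let $H=\exp L$ be the Mal'cev group of $L$, and put $H_a=\exp L_a$.

### First claim: the $H_a$ form a filtration, and $[H_a,t]\le H_{a+1}$

Suppose that a bracket of length at least two has an entry in $L_a$. Then all its rational multiples lie in $L_a$, because the scalar can be absorbed in another entry. By the Baker–Campbell–Hausdorff formula, $H_a$ is therefore a subgroup, and
$$\exp(-\xi)\exp(\xi+\eta)\in H_a\qquad\text{for }\xi\in L,\ \eta\in L_a.$$
This gives $[H_a,t]\le H_{a+1}$. Finally, the logarithm of $[\exp\xi,\exp\eta]$ is $[\xi,\eta]$ plus a rational combination of longer brackets having $[\xi,\eta]$ as an entry. Hence $[H_a,H_b]\le H_{a+b}$.

We now define
$$G=(H/H_n)\rtimes\langle t\rangle,\qquad \omega=p^c\alpha(x_0,y_0),\qquad w=\exp\omega,$$
and take for $G_a$ the image of $H_a$ when $a\ge2$.

### Second claim: $w-1\in\mathfrak p_{n,1}(G)$

Write $\varpi=\varpi(H)$. We first show that $I=\varpi/\varpi^n$ is a $\mathbb Q$-vector space. Since $H$ is nilpotent and uniquely divisible, its integral homology in positive degrees is uniquely divisible [11, Chapter I]. Suppose that $\varpi/\varpi^i$ is uniquely divisible. The homology sequence of
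$$0\to\varpi/\varpi^i\to\mathbb ZH/\varpi^i\to\mathbb Z\to0$$
and the five lemma show that the same holds for $\mathrm H_1(H,\mathbb ZH/\varpi^i)\cong\varpi^i/\varpi^{i+1}$. The assertion follows by induction on $i$.

Thus $I$ is a nilpotent $\mathbb Q$-algebra. By the Mal'cev correspondence, the homomorphism $H\to1+I$ comes from a Lie homomorphism $\lambda\colon L\to I$. If $h=\exp\xi$, the power series for $\log$ and $\exp$ give
$$\lambda(\xi)\in(h-1)(1+I),\qquad h-1\in\lambda(\xi)(1+I).$$
By (3.1),
$$\lambda(\omega)=\sum_j\lambda\big(p^{c_{j1}}v_{j1}^{(0)}\big)\cdots\lambda\big(p^{c_{jp}}v_{jp}^{(0)}\big).$$

So, modulo $\varpi^n$, the element $w-1$ is an integral combination of products $(g_1-1)\cdots(g_\ell-1)$ with $g_i\in H$. In each product, $p$ of the $g_i$ lie respectively in $H_{c_{j1}},\dots,H_{c_{jp}}$ for some $j$. These products map into $\mathfrak p_{n,1}(G)$, since $\sum_i(c_{ji}-8)=n$. So does $\varpi^n$, since $H=H_9$.

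### Third claim: $[w,{}_kt]$ has order $p$

The degree-$p$ part of $L$ is central, so $[w,{}_kt]=\exp((t-1)^k\omega)$. The Dynkin–Specht–Wever lemma applied to (3.1) gives $p\alpha=\sum_j[v_{j1},\dots,v_{jp}]$. Hence $p\omega\in L_c\subseteq L_n$, and the order of $[w,{}_kt]$ in $G$ divides $p$.

Consider a non-zero bracket of generators of total weight at least $n$. It has at most $p$ entries. Let $c'$ be the sum of the $c_{ji}$ over its heavy entries. Then
$$c'\ge n-p(k+9)>c-K.$$
Both $c'$ and $c$ are multiples of $K$, so $c'\ge c$. By (1), the bracket has exactly $p$ entries, all of them heavy.

Define a linear form $\psi$ on the degree-$p$ part of $L$ as follows: substitute $x_k\mapsto x$ and $y_k\mapsto y$, send the other variables to $0$, and apply $p^{-c}\chi$. On our bracket, $\psi$ takes a value in $p\mathbb Z$. This is clear if $c'>c$. If $c'=c$, it holds because the indices form a row, by (2). Therefore $\psi(L_n)\subseteq p\mathbb Z$.

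On the other hand, $\psi(t^i\omega)=0$ for $0\le i<k$, while $\psi(t^k\omega)=\chi(\alpha)$. Thus $\psi((t-1)^k\omega)\equiv1\pmod p$, and $(t-1)^k\omega\notin L_n$. This proves Proposition 3.1. ∎

## 4. Normal subgroups of unit groups

The next result is a multiplicative counterpart of Herstein's lemma on Lie ideals [10, Chapter 1]. Its proof uses the device of the Cartan–Brauer–Hua theorem, together with identities for $1+ab$ and $1+ba$ that are familiar from algebraic $K$-theory.

**Proposition 4.1.** *Let $R$ be a ring additively spanned by a group $U$ of units. Let $N\trianglelefteq U$, and let $\mathfrak a$ be the ideal generated by $[N,N]-1$. If $\mathfrak a$ is nilpotent and $1+\mathfrak a\le U$, then $[1+\mathfrak a^{12},U]\le N$.*

**Lemma 4.2.** *Under these hypotheses, a derivation $\partial$ from $R$ to a bimodule that vanishes on $N$ also vanishes on $\mathfrak a^3$.*

*Proof.* Let $\mathfrak t$ be the additive span of $[N,N]-1$. It is invariant under conjugation by $U$, so $\mathfrak a^i=\mathfrak t^iR=R\mathfrak t^i$. For $u\in U$ put $m_u=u^{-1}\partial u$. Applying $\partial$ to $us=(usu^{-1})u$ shows that $m_u$ commutes with every $s\in N$.

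Let $i\ge1$ be minimal such that $\mathfrak a^im_u=0$ for all $u$, and suppose that $i\ge4$. Take $\tau\in\mathfrak t^{i-2}$ and $s\in N$. Then $u+\tau s\in U$ and $\partial(\tau s)=0$. Since $2(i-2)\ge i$, we get
$$m_{u+\tau s}=(1+u^{-1}\tau s)^{-1}m_u=m_u-ms,\qquad\text{where }m=u^{-1}\tau m_u .$$
So every $ms$ commutes with $N$, and in particular $m$ does. For $s,s'\in N$ it follows that $mss'=s'ms=ms's$. Hence $m\mathfrak t=0$, that is, $\tau\mathfrak t\,m_u=0$. This gives $\mathfrak a^{i-1}m_u=0$ for all $u$, a contradiction.

Therefore $i\le3$, and $\partial(\tau u)=\tau um_u=0$ for all $\tau\in\mathfrak t^3$ and $u\in U$. ∎

*Proof of Proposition 4.1.* Write $\equiv$ for congruence modulo $N$ in $U$. Suppose that $a,a'\in\mathfrak a$ or that $b\in\mathfrak a$, and put $a''=(1+ab)^{-1}a'$. Then
$$1+(a+a')b=(1+ab)(1+a''b),\qquad 1+b(a+a')=(1+ba)(1+ba'').\tag{4.1}$$

For $i\ge1$ and $j\ge0$, let $P(i,j)$ be the statement that $1+ab\equiv1+ba$ for all $a\in\mathfrak a^i$ and $b\in\mathfrak a^j$. Here $\mathfrak a^0=R$. We have
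$$P(i,j)\Longrightarrow P(2i,j-i)\qquad\text{for }j\ge i.\tag{4.2}$$
Indeed, for $a_1,a_2\in\mathfrak a^i$ and $b\in\mathfrak a^{j-i}$,
$$1+a_1a_2b\equiv1+a_2ba_1\equiv1+ba_1a_2.$$
The products $a_1a_2$ form a set closed under left multiplication by $R$, so (4.1) extends the congruence to their sums.

Assume $P(j,j)$. By (4.2) we have $P(2j,0)$. Taking $b\in U$ there shows that $1+\mathfrak a^{2j}$ is central in $U$ modulo $N$. For $a,r\in\mathfrak a^j$ and $r'=r(1+r)^{-1}$ we then get
$$1+(1+a)r=(1+ar')(1+r)\equiv(1+r)(1+r'a)=1+r(1+a).$$
The left side is the conjugate of the right side by $(1+a)^{-1}$. So the image $A$ of $1+\mathfrak a^j$ in $U/N$ is abelian.

Write $A$ additively, let $\{r\}$ be the class of $1+r$, and define
$$\beta(x,r)=\{xr\}-\{rx\}\qquad(x\in R,\ r\in\mathfrak a^j).$$
By (4.1),
$$\beta(x+x',r)=\beta(x,r)+\beta((1+xr)^{-1}x',r),$$
$$\beta(x,r+r')=\beta(x,r)+\beta(x,(1+rx)^{-1}r').$$
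Now $\beta(x,r)=0$ if $x\in\mathfrak a^j$ or $r\in\mathfrak a^{2j}$. These formulas therefore show, first, that $\beta$ depends only on $x$ modulo $\mathfrak a^j$ and on $r$ modulo $\mathfrak a^{2j}$. They then show that $\beta$ is biadditive. Directly from the definition,
$$\beta(xx',r)=\beta(x,x'r)+\beta(x',rx).$$

Thus $x\mapsto\beta(x,\cdot)$ is a derivation into the bimodule $\operatorname{Hom}(\mathfrak a^j,A)$, with $(xfx')(r)=f(x'rx)$. It vanishes on $N$, because $1+sr=s(1+rs)s^{-1}$. Lemma 4.2 gives $P(3,j)$. If $j\ge7$, then (4.2) gives $P(6,j-3)$, and hence $P(j-1,j-1)$.

Since $\mathfrak a$ is nilpotent, $P(j,j)$ holds for large $j$. Therefore $P(6,6)$ holds, and $1+\mathfrak a^{12}$ is central modulo $N$. ∎

## 5. Units modulo a prime power

Let $G$ be a finite $p$-group with $\gamma_n(G)=1$, and let $q>1$ be a power of $p$. Put $R=(\mathbb Z/q)G$; its augmentation ideal is nilpotent. Let $J$ be the ideal generated by $G'''-1$, and set
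$$U=G(1+J),\qquad S=G\,[U,1+J],\qquad N=N(G,q)=\gamma_n(S).$$
Since $S$ contains $[U,U]$, both $S$ and $N$ are normal in $U$. Since $\gamma_n(G)=1$, we have $N\le1+J$. So Proposition 4.1 applies, and we keep its notation $\mathfrak a$. Moreover,
$$[v,g_1,\dots,g_n]\in N\qquad\text{for all }v\in1+J,\ g_i\in G.\tag{5.1}$$

Fix a saturated group $\Omega$ with $\Omega_n=1$. A *test* of a subgroup $X\le\Omega$ is a pair $(G,q)$ as above, together with a homomorphism $X\to G$. In a test, elements and subsets of $\mathbb ZX$ stand for their images in $R$.

A statement holds *eventually* if it holds in every test of some finitely generated subgroup of $\Omega$. A finite conjunction of such statements again holds eventually. For example, by (2.2), any given element of $\Omega_8$ eventually lies in $G'''$.

**Proposition 5.1.** *If $w\in\Omega$ and $w-1\in\mathfrak p_{n,1}(\Omega)$, then eventually $[w,U]\le N$.*

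### First claim: products are leading terms of commutators

*For every finitely generated $Y\le\Omega$ and every $\ell\ge1$, there is a finitely generated $Z\ge Y$ such that eventually*
$$1+\mathfrak p_{n,\ell}(Y)\subseteq N\,(1+\mathfrak p_{n,\ell+1}(Z)).$$

Modulo $\mathfrak p_{n,\ell+1}(Y)$, the additive group $\mathfrak p_{n,\ell}(Y)$ is generated by finitely many products
$$x=(y_1-1)\cdots(y_\ell-1),\qquad y_i\in Y_{8+r_i},\quad\textstyle\sum r_i=n.$$
For each of them, choose independent chains $(\sigma_i,u_{ij})$ of type $(8,1,r_i)$ ending at $y_i$. Let $Z$ be generated by $Y$ and all these chains.

In a test, write $\mathfrak p_{r,\ell}$ for the image of $\mathfrak p_{r,\ell}(Z)$, and identify $(1+\mathfrak p_{r,\ell})/(1+\mathfrak p_{r,\ell+1})$ with $\mathfrak p_{r,\ell}/\mathfrak p_{r,\ell+1}$. We have
$$[1+z,\sigma]=1+(1+z)^{-1}(z^\sigma-z).$$
By (2.1), commutation with $\sigma\in Z$ therefore induces the map
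$$\mathfrak p_{r,\ell}/\mathfrak p_{r,\ell+1}\to\mathfrak p_{r+1,\ell}/\mathfrak p_{r+1,\ell+1},\qquad z\mapsto z^\sigma-z .$$
Apply this map, with $\sigma=\sigma_i$, to a product $(u_{1j_1}-1)\cdots(u_{\ell j_\ell}-1)$ in which $j_i<r_i$. By independence, its effect is to replace $j_i$ by $j_i+1$. Hence
$$\big[1+(u_{10}-1)\cdots(u_{\ell0}-1),\ {}_{r_1}\sigma_1,\dots,{}_{r_\ell}\sigma_\ell\big]\equiv1+x\pmod{\mathfrak p_{n,\ell+1}}.$$
Eventually $u_{10}\in G'''$, and then the left side belongs to $N$ by (5.1). The claim follows.

### Second claim: long products lie in $\mathfrak a$

*For each $b\ge8$ there is an integer $C_b$, depending only on $b$ and $n$, such that for every finitely generated $Y\le\Omega$ we eventually have $\varpi(Y_b)^{C_b}\subseteq\mathfrak a$.*

We use descending induction on $b$, with $C_b=1$ for $b\ge n$. Put $m=2n+3$, and fix a finite generating set of $Y_b$. For every $m$-tuple $y_1,\dots,y_m$ from this set, choose independent chains of type $(b-1,1,1)$, so that $y_i=[u_i,\sigma_i]$. Let $Z$ be generated by $Y$ and all these chains.

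In a test, let $B\subseteq R$ be the image of $\mathbb ZZ$. Let $\mathfrak k$ be the ideal of $B$ generated by $Z_{b+1}-1$. In $B/\mathfrak k$ the elements of $Y_b$ are central, and the $u_i$ commute with each other. Let $\mathfrak z$ be the ideal of $B/\mathfrak k$ generated by $Y_b-1$.

Fix a tuple, write $z_i=y_i-1$, and define
$$g=u_1\cdots u_n\,u_m,\qquad v=[1+z_{2n+1}g,\ \sigma_1,\dots,\sigma_n],$$
$$g'=u_{n+1}\cdots u_{2n}\,\sigma_m,\qquad v'=[1+z_{2n+2}g',\ \sigma_{n+1},\dots,\sigma_{2n}].$$
Eventually $Y_b\le G'''$. Then $v,v'\in N$ by (5.1), and so $vv'-v'v\in\mathfrak a\cap B$.

We compute this element in $B/\mathfrak k$. For $i\le n$ we have $g^{\sigma_i}=gy_i$. So $\sigma_i$ preserves the commutative subring $A$ generated by $g$ and $Y_b$, and acts trivially on $A/\varpi(Y_b)A$. Taking the commutators one at a time gives
$$v\in1+z_1\cdots z_n\,z_{2n+1}\,g+\varpi(Y_b)^{n+2}A.$$
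The corresponding formula holds for $v'$ in the subring $A'$ generated by $g'$ and $Y_b$. Since $[g,g']=y_m$, we have $gg'-g'g=z_mg'g$, and $A$ commutes with $A'$ modulo $\mathfrak z$. Therefore
$$vv'-v'v\equiv z_1\cdots z_m\,g'g\pmod{\mathfrak z^{m+1}}.$$

As the tuple varies, the products $z_1\cdots z_m$ generate $\mathfrak z^m$. So $\mathfrak z^m$ is contained in the sum of $\mathfrak z^{m+1}$ and the image of $\mathfrak a\cap B$. Since $\mathfrak z$ is nilpotent, it follows that
$$\varpi(Y_b)^m\subseteq(\mathfrak a\cap B)+\mathfrak k .$$
The subgroup $Z_{b+1}$ is normal in $Z$, so $\mathfrak k^{C_{b+1}}=\varpi(Z_{b+1})^{C_{b+1}}B$. By induction, this is eventually contained in $\mathfrak a$. We may thus take $C_b=mC_{b+1}$.

*Proof of Proposition 5.1.* We have $w-1\in\mathfrak p_{n,1}(Y)$ for some finitely generated $Y$. Apply the first claim repeatedly, until $\ell$ reaches $12C_8$. This yields a finitely generated $Z$ such that eventually
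$$w\in N\big(1+\varpi(Z_8)^{12C_8}\big).$$
The constant $C_8$ does not depend on $Z$. So the second claim gives, eventually, $w\in N(1+\mathfrak a^{12})$. We conclude by Proposition 4.1. ∎

## 6. Units over the integers

We use two classical theorems.

**Roquette** ([21]; see also [5, Chapter 9]). Let $G$ be a finite $p$-group. Every simple $\mathbb QG$-module is induced from a simple module, with the same endomorphism algebra, of a subgroup $P$ that acts on it through a cyclic, dihedral, semidihedral or generalized quaternion group.

**Bass** [3, Theorems 4.2 and 11.1]. Let $\mathcal O$ be a ring that is finitely generated as an abelian group, let $\mathfrak q$ be an ideal, and let $d\ge4$. Then
$$[\mathrm{GL}_d(\mathcal O),\mathrm{GL}_d(\mathcal O,\mathfrak q)]\le E_d(\mathcal O,\mathfrak q).$$
Here $\mathrm{GL}_d(\mathcal O,\mathfrak q)$ is the congruence subgroup. The group $E_d(\mathcal O,\mathfrak q)$ is the normal closure, in the elementary group $E_d(\mathcal O)$, of the elementary matrices $e_{ij}(x)$ with $x\in\mathfrak q$.

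**Proposition 6.1.** *Let $G$ be a finite $p$-group with $\gamma_n(G)=1$. If $v\in G$ lies in $N(G,q)$ for all powers $q>1$ of $p$, then $[v,G]\le\gamma_n(V(\mathbb ZG))$.*

*Proof.* The group $V=V(\mathbb ZG)$ is arithmetic, hence finitely generated [4]. The elements of $[v,G]$ have $p$-power order. It therefore suffices to prove that $\rho([v,G])=1$ for every homomorphism $\rho$ from $V$ to a finite $p$-group $\Pi$ with $\gamma_n(\Pi)=1$.

By Roquette's theorem, each simple factor of $\mathbb QG$ has the form $M_d(A)$, where $d=[G:P]$ and $A$ is a simple factor of $\mathbb QP$. In this factor, $\mathbb ZG$ maps into $M_d(\mathcal O)$, where $\mathcal O$ is the image of $\mathbb ZP$. If $d\le3$, then $P\ge G'$, and the normal subgroup $P''\ge G'''$ acts trivially. Thus $\mathbb ZG$ is contained in an order
$$\mathfrak M_0\times\mathfrak M\subset\mathbb QG,\qquad \mathfrak M=\prod_iM_{d_i}(\mathcal O_i),\quad d_i\ge4,$$
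such that $G'''$ maps trivially to $\mathfrak M_0$. The trace of the regular representation shows that every order containing $\mathbb ZG$ lies in $|G|^{-1}\mathbb ZG$. Hence $|G|\mathfrak M\subseteq\mathbb ZG$.

Let $\Gamma$ be the group of units of $\mathbb ZG$ whose $\mathfrak M_0$-component is $1$. It is a normal subgroup of $V$, and we also regard it as a subgroup of $\mathfrak M^\times$. Since $v\in1+J$, we have $v\in G'''\le\Gamma$. We take $q=p\,|G|\,|\Pi|$.

*Commutators lift to $\Gamma$.* Let $u\in U$ and $u'\in1+J$. Lift them to units of $\mathbb Z_pG$, choosing the lift of $u'$ with $\mathfrak M_0$-component $1$. Their commutator $\kappa$ has $\mathfrak M_0$-component $1$. By Bass's theorem for the unit ideal, the image of $\kappa$ in $\mathfrak M/q|G|\mathfrak M$ is a product of elementary matrices. So this image lifts to some $\gamma\in\mathfrak M^\times$, to which we give $\mathfrak M_0$-component $1$. Then $\gamma^{\pm1}-\kappa^{\pm1}\in q\mathbb Z_pG$, and hence
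$$\gamma^{\pm1}\in\mathbb Z_pG\cap|G|^{-1}\mathbb ZG=\mathbb ZG .$$
Thus $\gamma\in\Gamma$, and $\gamma$ reduces to $[u,u']$ modulo $q$.

It follows that the image of $G\Gamma$ in $(\mathbb Z/q)G$ contains $S$. Hence there is $v'\in\gamma_n(G\Gamma)$ congruent to $v$ modulo $q$. We have $\rho(v')=1$, and $v'\in\Gamma$ because $\gamma_n(G)=1$. Therefore
$$\theta=v'^{-1}v\in\Gamma\cap\prod_i\mathrm{GL}_{d_i}(\mathcal O_i,q\mathcal O_i),\qquad \rho(\theta)=\rho(v).$$

*The remaining error is central.* By Bass's theorem,
$$[\theta,G]\le\prod_iE_{d_i}(\mathcal O_i,q\mathcal O_i).$$
This group is generated by conjugates of elementary matrices
$$e_{ab}(qx)=e_{ab}(p|G|x)^{|\Pi|}.$$
Every $\mathfrak M^\times$-conjugate of $e_{ab}(\pm p|G|x)$ lies in $1+|G|\mathfrak M$, and hence in $\Gamma$. So the generators are $|\Pi|$th powers in $V$, and $\rho$ kills them. We obtain $\rho([v,G])=\rho([\theta,G])=1$. ∎

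## 7. Proof of Theorems 1.1, A and B

*Proof of Theorem 1.1.* Take $n,w,t$ from Proposition 3.1. By Lemma 2.1, embed the filtered group containing them in a saturated group $\Omega$ with $\Omega_n=1$. Then $w-1\in\mathfrak p_{n,1}(\Omega)$, which is contained in $\varpi(\Omega)^n$ by (2.2).

Choose a finitely generated subgroup $X\le\Omega$ containing $w$ and $t$. Take it large enough that $w\in\delta_n(X)$, and that the conclusion of Proposition 5.1 holds in every test of $X$. The element $[w,{}_kt]$ has order $p$, so it survives in a finite $p$-quotient $G$ of $X$. Clearly $\gamma_n(G)=1$ and $w\in\delta_n(G)$.

For every $q$, the pair $(G,q)$ is a test of $X$, so $[w,t]\in N(G,q)$. Proposition 6.1 now gives $[w,t,t]\in\gamma_n(V(\mathbb ZG))$. ∎

Theorem B follows at once.

*Proof of Theorem A.* Take $G$ from Theorem 1.1, and suppose that $G\le\Lambda^\times$ for a ring $\Lambda$. The induced homomorphism $\mathbb ZG\to\Lambda$ shows that $z=[w,t,t]$ lies in $\gamma_n(\Lambda^\times)$. Every homomorphism from $\Lambda^\times$ or from $V(\mathbb ZG)$ to $G$ therefore maps $z$ into $\gamma_n(G)=1$. Since $z\ne1$, none of them is a retraction. ∎

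## 8. An example

For $p=2$, the identity (3.1) may be taken to be
$$xy-yx=2x\cdot y+x\cdot x+y\cdot y+(-x-y)\cdot(x+y).$$
The integers $c_{j1}=jK$ and $c_{j2}=(9-j)K$, for $j=1,\dots,4$, satisfy conditions (1) and (2) of §3 with $c=9K$. Taking $k=2$ and $K=39$ gives $n=335$. So there is a finite $2$-group $G$ of class at most $334$ that has no normal complement in $V(\mathbb ZG)$, and in which $\delta_{335}(G)$ is not central. We have not tried to minimize the class.

## References

1. L. Bartholdi and R. Mikhailov, *Group and Lie algebra filtrations and homotopy groups of spheres*, arXiv:1805.10894.
2. L. Bartholdi and I. B. S. Passi, *Lie dimension subrings*, Internat. J. Algebra Comput. **25** (2015), 1301–1325.
3. H. Bass, *K-theory and stable algebra*, Publ. Math. IHÉS **22** (1964), 5–60.
4. A. Borel and Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. **75** (1962), 485–535.
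5. S. Bouc, *Biset functors for finite groups*, Lecture Notes in Math. 1990, Springer, 2010.
6. G. H. Cliff, S. K. Sehgal and A. R. Weiss, *Units of integral group rings of metabelian groups*, J. Algebra **73** (1981), 167–185.
7. P. M. Cohn, *A remark on the Birkhoff–Witt theorem*, J. London Math. Soc. **38** (1963), 197–203.
8. R. K. Dennis, *The structure of the unit group of group rings*, in Ring Theory II, Dekker, 1977, 103–130.
9. N. Gupta and Yu. Kuz'min, *On varietal quotients defined by ideals generated by Fox derivatives*, J. Pure Appl. Algebra **78** (1992), 165–172.
10. I. N. Herstein, *Topics in ring theory*, University of Chicago Press, 1969.
11. P. Hilton, G. Mislin and J. Roitberg, *Localization of nilpotent groups and spaces*, North-Holland, 1975.
12. T. C. Hurley and S. K. Sehgal, *The Lie dimension subgroup conjecture*, J. Algebra **143** (1991), 46–56.
13. V. Ionin, R. Mikhailov and T. Petrov, *Dimension subrings of Lie rings*, arXiv:2610.02042.
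14. L. R. Ivory, *A note on normal complements in mod $p$ envelopes*, Proc. Amer. Math. Soc. **79** (1980), 9–12.
15. N. Jacobson, *Lie algebras*, Interscience, 1962.
16. E. I. Khukhro and V. D. Mazurov (eds.), *Unsolved problems in group theory: the Kourovka Notebook*, arXiv:1401.0300.
17. D. S. Passman and P. F. Smith, *Units in integral group rings*, J. Algebra **69** (1981), 213–239.
18. E. Rips, *On the fourth integer dimension subgroup*, Israel J. Math. **12** (1972), 342–346.
19. K. W. Roggenkamp and L. L. Scott, *Units in metabelian group rings: non-splitting examples for normalized units*, J. Pure Appl. Algebra **27** (1983), 299–314.
20. K. W. Roggenkamp and L. L. Scott, *Isomorphisms of $p$-adic group rings*, Ann. of Math. **126** (1987), 593–647.
21. P. Roquette, *Realisierung von Darstellungen endlicher nilpotenter Gruppen*, Arch. Math. **9** (1958), 241–250.
22. R. Sandling, *Group rings of circle and unit groups*, Math. Z. **140** (1974), 195–202.
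23. S. K. Sehgal, *Units in integral group rings*, Longman, 1993.
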